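# A universal complexity exponent for high-dimensional semilinear elliptic PDEs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Beck, Gonon and Jentzen showed that semilinear elliptic PDEs with strongly monotone, globally Lipschitz nonlinearities can be solved at a cost polynomial in the dimension $d$ and the inverse accuracy $1/\varepsilon$. The degree of their polynomial is at least of order $\kappa\log\kappa$, where $\kappa$ is the ratio of the Lipschitz constant to the monotonicity constant. We prove that the exponent of $1/\varepsilon$ can be taken to be an absolute constant, with only polynomial dependence on $\kappa$. We also replace the Lipschitz assumption by continuity and polynomial growth. The underlying theorem holds for arbitrary Markov chains, and gives a fully polynomial additive approximation scheme for optimal stopping and Dynkin games from a simulator.

## 1. Introduction

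Consider the equation
$$\mathcal Au(x):=\tfrac12\operatorname{Trace}\big(\Sigma\Sigma^*\operatorname{Hess}u(x)\big)=f(x,u(x)),\qquad x\in\mathbb R^d. \tag{1}$$

### Previous results

Beck, Gonon and Jentzen [1, Theorem 3.16] assume that all difference quotients of $f(x,\cdot)$ lie in $[\lambda-L,\lambda+L]$, with $L<\lambda$, and that the data grow polynomially in $x$ and $d$. Their multilevel Picard method computes $u(x)$ with root mean square (RMS) error $\varepsilon$ at cost $O(d^{1+\vartheta\alpha}\varepsilon^{-\alpha})$. Here $\vartheta$ depends on the growth exponents, and
$$\alpha=\frac{\ln(3M)}{-\ln\big(M^{-1/2}+(1+M^{-1/2})\sqrt{L/\lambda}\big)},\qquad M>\Big(\frac{\sqrt\lambda+\sqrt L}{\sqrt\lambda-\sqrt L}\Big)^2 .$$
Put $\kappa=(\lambda+L)/(\lambda-L)$. Since $M>\kappa^2$ and $\ln(\lambda/L)\le 2/(\kappa-1)$, every admissible $M$ gives
$$\alpha\ge(\kappa-1)\ln(3\kappa^2).$$

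To my knowledge, this is still the best published bound for this class in high dimension. The extension to discounted Bellman equations by Beck, Jentzen, Kleinberg and Kruse [2] also has an exponent that blows up, as the discount factor tends to one. The grid scheme for infinite-horizon problems in [3] has cost exponential in $d$.

For optimal stopping with a simulator, Chen and Goldberg [4] obtain a cost polynomial in the horizon for each *fixed* $\varepsilon$. The recent multiplicative approximation scheme of [5] uses stronger oracles, and its running time bound is at least exponential in $1/\varepsilon$.

### New results

We count function evaluations, scalar random variables and real arithmetic operations, including elementary functions, at unit cost. The algorithm also uses finitely many fixed Fourier series, independent of the problem. Sampling a term of one of them counts as one operation.

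**Theorem 1.** *There is an absolute constant $C_0$, and for each integer $p\ge2$ a constant $c(p)$, with the following property. Let $d\in\mathbb N$, $K\ge2$, and let $\Sigma\in\mathbb R^{d\times d}$ have Frobenius norm at most $K$. Let $f$ be continuous, with*
$$f(x,v)-f(x,w)\ge \frac{v-w}{K}\quad(v\ge w),\qquad |f(x,v)|\le K(1+|x|+|v|)^p .$$
*Let $u$ be a continuous viscosity solution of (1) such that $\sup_x|u(x)|e^{-\delta|x|}<\infty$ for all $\delta>0$. Then, for $|x|\le K$ and $\varepsilon\in(0,1]$, a randomized algorithm computes $u(x)$ with RMS error at most $\varepsilon$ at worst-case cost at most*
$$d^2K^{c(p)}\varepsilon^{-C_0}.$$

Every family covered by [1, Theorem 3.16] satisfies these hypotheses with $K=O\big(d^{a}(1+\lambda+(\lambda-L)^{-1})\big)$, where $a$ depends only on the growth exponents. So neither the exponent of $d$ nor that of $1/\varepsilon$ depends on $L$ or $\lambda$. Theorem 1 also covers nonlinearities excluded from [1], such as $v+v^3+g(x)$ and $v+v^{1/3}+g(x)$ with $g$ continuous and of polynomial growth.

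The constant $C_0$ produced by the proof is very large, and I make no claim of practicality. For small $L/\lambda$ the exponent of [1] is smaller.

Theorem 1 follows from a result on Markov chains. Let $\Pi$ be a Markov kernel on an arbitrary measurable space $\mathsf X$, and suppose that sampling from $\Pi(x,\cdot)$ has unit cost. For $T\ge1$ put
$$\beta=1-1/T,\qquad \mathcal L=\beta\Pi-I .$$
We write $f(v)$ for the function $x\mapsto f(x,v(x))$.

**Theorem 2.** *There is an absolute constant $C_1$ with the following property. Let $f:\mathsf X\times\mathbb R\to[-1,1]$ be measurable and nondecreasing in its second variable, and let $\varepsilon\in(0,1]$. There is a bounded function $u_\varepsilon$ with*
$$f(u_\varepsilon-\varepsilon)\le\mathcal Lu_\varepsilon\le f(u_\varepsilon+\varepsilon) \tag{2}$$
*whose value at any given point can be computed with RMS error at most $\varepsilon$ at worst-case cost at most $(2T/\varepsilon)^{C_1}$.*

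By Lemma 4(ii) below, $u_\varepsilon$ is within $\varepsilon$ of any bounded solution of $\mathcal Lu=f(u)$.

**Corollary 3.** *Consider an optimal stopping problem with horizon $H$ and rewards $g\in[0,1]$, or a Dynkin game with payoffs $0\le g\le g'\le1$. The dynamics and payoffs may depend on the whole history. Given a simulator for one step conditional on the history, the value can be computed with RMS error $\varepsilon$ at cost $(2H/\varepsilon)^{O(1)}$, with an absolute exponent.*

### Method

We construct a two-parameter array of sub- and supersolutions. Increasing the index $m$ halves a bound on the potential of the remaining uncertainty about $f(u)$. Increasing $k$ halves the scale at which $f$ is smoothed. Each entry is obtained from three earlier entries by a bounded number of linear solves. Their killing rates are proportional to the remaining uncertainty, and can be simulated by thinning earlier rates by bounded factors. The cost is therefore $e^{O(m+k)}$, and $m,k=O(\log(2T/\varepsilon))$ suffices.

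The known ingredients are monotone iteration [7], a discrete form of Kato's inequality, multilevel telescoping as in [1, 6], Poisson thinning [8], the Poisson product estimator [9], and Bernoulli factories and races [10, 11]. Constant-cost factories for smooth functions are also used in [12]. The only result used without proof, beyond textbook facts, is a linear Feynman–Kac formula stated in Section 6.

## 2. Preliminaries

In Sections 2–5 all functions of the state are bounded and measurable, and $\|\cdot\|$ is the supremum norm. Note that $\|\mathcal L^{-1}\|\le T$, and that $\mathcal L\theta=-\theta/T$ for constants $\theta$.

**Lemma 4.** *Let $g(x,v)$ be nondecreasing in $v$, and let $\theta,\theta'\ge0$ be constants.*

*(i) If $\mathcal Lt\ge0$ on $\{t>\theta\}$, then $t\le\theta$.*

*(ii) If $\mathcal Lv\ge g(v-\theta)$ and $\mathcal Lw\le g(w+\theta')$, then $v\le w+\theta+\theta'$.*

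*(iii) For a function $a\ge0$, the operator $a-\mathcal L$ has a positive inverse, and $(a-\mathcal L)^{-1}a\le1$.*

*(iv) If $g$ is bounded and uniformly Lipschitz in $v$, then $\mathcal Lv=g(v)$ has a solution.*

*Proof.* (i) If $\sup t>\theta$, then $\sup t\le\beta\sup t$, which is impossible. (ii) Apply (i) to $v-w$. (iii) Use the Neumann series and $(a-\mathcal L)1\ge a$. (iv) If $\ell$ is a Lipschitz constant, then $v\mapsto(\beta\Pi v+\ell v-g(v))/(1+\ell)$ is a contraction. ∎

**Normalization.** Put $N=\lceil4T/\varepsilon\rceil$. Replace $f(x,\cdot)$ by the piecewise linear interpolant of $v\mapsto f(x,Tv)/T$ on the grid $N^{-1}\mathbb Z$. Let $u$ solve $\mathcal Lu=f(u)$ for this new $f$. Then $\|u\|\le1$, and $u_\varepsilon=Tu$ satisfies (2) for the original nonlinearity. It suffices to compute $u$ with RMS error $4/N$.

Without changing $u$, we make $f(x,\cdot)$ constant on $(-\infty,-1]$ and on $[1,\infty)$.

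**Thresholds.** Let $\mathsf Y=\mathsf X\times[-1,1]$, with points $(x,b)$. Functions on $\mathsf X$ are also regarded as functions on $\mathsf Y$. Write
$$\langle h\rangle(x)=\tfrac12\int_{-1}^1h(x,b)\,db .$$
Put $r(x)=f(x,-1)$ and $q(x,b)=2\partial_bf(x,b)\in[0,4N/T]$, using right derivatives. Then
$$f(v)=\langle r+q\mathbf 1_{\{b<v\}}\rangle .$$
For functions $a>0$ and $h$ on $\mathsf Y$, put
$$P_ah=(\langle a\rangle-\mathcal L)^{-1}\langle ah\rangle .$$
The operator $P_a$ is positive, and $P_a1\le1$.

**Constants.** Fix
$$\eta=\tfrac1{200},\qquad n=3000/\eta,\qquad \gamma=\tfrac1{40n},\qquad s=24,\qquad \sigma_k=2^{-k}.$$
Note that $2^s\ge20n$.

Fix a smooth function $\chi$ with $0\le\chi'\le1$, $\chi=0$ on $(-\infty,-1]$, and $\chi(t)+\chi(-t)=1$. Its primitive $\Xi(t)=\int_{-\infty}^t\chi$ is convex, and satisfies $\Xi(t)=t+\Xi(-t)\ge t^+$ and $\Xi(1)=1$.

## 3. An array of brackets

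A *bracket at scale $\sigma$* consists of functions $v^\pm$ on $\mathsf X$ and $\phi^\pm,e^\pm,B$ on $\mathsf Y$ such that:

- **(B1)** $r\le\phi^-\le\phi^+\le r+q$, $\;e^\pm\ge0$, $\;B>0$, and $B\ge\phi^+-\phi^-+e^++e^-$.
- **(B2)** $\mathcal Lv^-=\langle\phi^-+e^-\rangle$ and $\mathcal Lv^+=\langle\phi^+-e^+\rangle$.
- **(B3)** For each sign, $\phi^\pm=r+q$ where $b<v^\pm-4\sigma$, and $\phi^\pm=r$ where $b>v^\pm+4\sigma$.

Thus $\langle\phi^\pm\rangle$ approximates $f(v^\pm)$, and $e^\pm$ is a residual. By (B3) and Lemma 4(ii),
$$f(v^\pm-4\sigma)\le\langle\phi^\pm\rangle\le f(v^\pm+4\sigma),\qquad v^--4\sigma\le u\le v^++4\sigma. \tag{3}$$

For all integers $m,k\ge0$ we construct a bracket $(m,k)$ at scale $\sigma_k$. We use the following notation.

- Its *parent* is $(m-1,k+s)$. Objects of the parent carry a subscript $*$.
- Its *predecessor* is $(m,k-1)$. Objects of the predecessor carry a hat.
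- Objects of $(m-1,k+s-1)$ carry both marks.

The construction is by induction on the *depth* $k+(s+1)m$, which is smaller for all three of these brackets. We maintain
$$\|v^\pm-\hat v^\pm\|\le2n\sigma_k\qquad(k\ge1), \tag{4}$$
$$v^-\ge v_*^--3\sigma_k,\qquad v^+\le v_*^++3\sigma_k,\qquad \phi_*^-\le\phi^\pm\le\phi_*^+\qquad(m\ge1). \tag{5}$$

For $m=0$ and every $k$, take
$$v^\pm=\pm1,\quad \phi^-=r,\quad\phi^+=r+q,\quad e^\pm=1/T\pm f(\cdot,\pm1),\quad B=8N/T.$$
For $m\ge1$, let $(m,0)$ be a copy of its parent. All requirements hold in these cases.

Now let $m,k\ge1$ and $\sigma=\sigma_k$. Define
$$c=\phi_*^+-\phi_*^-,\qquad A=B_*+\hat B+\hat B_*,\qquad \rho=c+\gamma A,$$
$$G(w)=\phi_*^-+c\,\chi\Big(\frac{w-b}\sigma\Big).$$
The parent has scale at most $\sigma/4$. Its properties (B1) and (B3) give, pointwise in $x$:

- **(G1)** If $w\le w'$, then $0\le G(w')-G(w)\le c(w'-w)/\sigma$.
- **(G2)** If $w\ge v_*^--3\sigma$, then $G(w)=r$ for $b>w+4\sigma$, and so $\langle G(w)\rangle\le f(w+4\sigma)$. If $w\le v_*^++3\sigma$, then $G(w)=r+q$ for $b<w-4\sigma$.
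- **(G3)** If $w\le v_*^--2\sigma$, then $G(w)=\phi_*^-$.

For (G3), note that $c=0$ when $b<v_*^--\sigma$, while the factor $\chi$ vanishes for all other $b$.

We construct the lower half of the bracket, omitting the superscript "$-$".

### Step 1: merge the predecessor and the parent

Put $\psi_1=\hat v-12\sigma$, $\psi_2=v_*-2\sigma$, and
$$\psi=\psi_1-\sigma+\sigma\,\Xi\Big(\frac{\psi_2-\psi_1}\sigma\Big),\qquad \pi_2=\chi\Big(\frac{\psi_2-\psi_1}\sigma\Big),\qquad\pi_1=1-\pi_2 .$$
Then $\psi\ge\max(\psi_1,\psi_2)-\sigma$, and $\psi\le\psi_i$ wherever $\pi_i>0$. By convexity,
$$\psi(x')-\psi(x)\ge\sum_i\pi_i(x)\big(\psi_i(x')-\psi_i(x)\big).$$
Since $\mathcal L=\beta(\Pi-I)-I/T$ and $\psi\le\sum_i\pi_i\psi_i$, it follows that $\mathcal L\psi\ge\sum_i\pi_i\mathcal L\psi_i$.

Where $\pi_1>0$, (3) and (G2) give
$$\mathcal L\psi_1\ge f(\hat v-8\sigma)\ge f(\psi+4\sigma)\ge\langle G(\psi)\rangle.$$
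Where $\pi_2>0$, (G3) gives $\mathcal L\psi_2\ge\langle\phi_*\rangle=\langle G(\psi)\rangle$. Hence $\mathcal L\psi\ge\langle G(\psi)\rangle$ everywhere.

### Step 2: obtain an explicit residual

Define
$$w_0=\psi+(\langle A\rangle/\sigma-\mathcal L)^{-1}\big(\mathcal L\psi-\langle G(\psi)\rangle\big),$$
$$e_0=A(w_0-\psi)/\sigma-G(w_0)+G(\psi).$$
Then $w_0\ge\psi$ and $\mathcal Lw_0=\langle G(w_0)+e_0\rangle$. Also $e_0\ge0$, by (G1) and $c\le A$.

For any bracket with a parent, put $j=\phi+e-\phi_*-e_*$, so that $\mathcal L(v-v_*)=\langle j\rangle$. Set
$$\tilde v=\hat v+v_*-\hat v_*,\qquad J=\hat j+e_*+\phi_*-G(\psi).$$
Then $\mathcal L\tilde v=\langle J+G(\psi)\rangle$. Applying $\langle A\rangle/\sigma-\mathcal L$ to $w_0-\tilde v$ gives
$$w_0=\tilde v+P_{A/\sigma}\big(\psi-\tilde v+\sigma J/A\big). \tag{6}$$

By (B1) and (5), $|J|\le A$. By (4) for the parent, $|\tilde v-\hat v|\le\sigma$. By (5) for the predecessor, $\tilde v\ge v_*-6\sigma$. Therefore $\psi\le\max(\psi_1,\psi_2)\le\tilde v+4\sigma$, and (6) yields
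$$\hat v-13\sigma\le\psi\le w_0\le\hat v+6\sigma,\qquad 0\le e_0\le19A. \tag{7}$$

### Step 3: iterate with bounded increments

For $i=0,\dots,n-1$, put
$$a_i=\frac{\rho+e_i}\sigma,\qquad \Delta_i=\sigma P_{a_i}\Big(\frac{e_i}{\rho+e_i}\Big),\qquad w_{i+1}=w_i+\Delta_i,$$
$$e_{i+1}=a_i\Delta_i-G(w_{i+1})+G(w_i).$$
We have $\mathcal L\Delta_i=\langle a_i\Delta_i-e_i\rangle$. Using (G1) and $c\le\rho$, induction gives
$$0\le\Delta_i\le\sigma,\qquad 0\le e_{i+1}\le(\rho+e_i)\Delta_i/\sigma,\qquad \mathcal Lw_{i+1}=\langle G(w_{i+1})+e_{i+1}\rangle. \tag{8}$$
Set $v^-=w_n$, $\phi^-=G(w_n)$ and $e^-=e_n$.

### Completing the bracket

The upper half is the mirror image, with the same $A$, $\rho$ and $G$. Precisely, apply Steps 1–3 after the substitution
$$(b,\,v^\pm,\,\phi^\pm,\,e^\pm,\,r,\,r+q)\mapsto(-b,\,-v^\mp,\,-\phi^\mp,\,e^\mp,\,-r-q,\,-r),$$
and then substitute back. This preserves the form of $G$, because $\chi(t)+\chi(-t)=1$. The steps do not use that $r$ is independent of $b$. Finally put
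$$B=\phi^+-\phi^-+e^++e^-+\gamma A. \tag{9}$$

Property (B2) follows from (8). Since $\mathcal Lv^-\ge\langle G(v^-)\rangle$ and $\mathcal Lv^+\le\langle G(v^+)\rangle$, Lemma 4(ii) gives $v^-\le v^+$. Hence $\phi^-\le\phi^+$, which proves (B1). Moreover,
$$v_*^--3\sigma\le\psi\le v^-\le v^+\le v_*^++3\sigma.$$
This gives (5), and (B3) follows from (G2). Finally, (7) and (8) give (4). The construction is complete.

We will also use
$$\|v^\pm_{m,0}\|\le2. \tag{10}$$
Indeed, for $m\ge1$ we have $v^-_{m,0}=v^-_{m-1,s}\le1+4\sigma_s$ by (3). Iterating (5) gives $v^-_{m-1,s}\ge-1-3\sum_{i\ge1}2^{-is}$. The upper half is symmetric.

## 4. Convergence

We measure $B$ through potentials that do not depend on $k$. For a sequence $(g_k)_{k\ge1}$ of functions on $\mathsf X$, write $g_k\preceq[U,\theta]$ if there are functions $\xi_k$ such that
$$g_k\le-\mathcal L(U+\xi_k),\qquad\|\xi_k\|\le\theta\sigma_k\qquad\text{for all }k\ge1 .$$
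This relation respects nonnegative linear combinations. Potentials and limits in $k$ are used only in the analysis.

**Proposition 5.** *For every $m\ge0$ there is a function $U_m$ with*
$$\|U_m\|\le8N2^{-m},\qquad\langle B_{m,k}\rangle\preceq[U_m,10n].$$
*For $m\ge1$ and $k\ge0$,*
$$\|v^-_{m,k}-u\|\le7\cdot2^{-k}+N2^{-m}. \tag{11}$$

*Proof.* Take $U_0=8N$. Let $m\ge1$ and put $U=U_{m-1}$. We omit the index $m$ from objects in row $m$. Since $2^s\ge20n$, the induction hypothesis gives
$$\langle B_{m-1,k+s}\rangle\preceq[U,\tfrac12],\qquad\langle B_{m-1,k+s-1}\rangle\preceq[U,1]. \tag{12}$$

**(a) Potentials for $A$ and $\rho$.** Let $W_k=v_k^+-v_k^-$. By (4), $W_k$ converges uniformly to some $W\ge0$, and $\|W_k-W\|\le4n\sigma_k$. By (10), $\|W\|\le4+4n$. For $k\ge1$, (B2) and (9) give
$$\langle B_k\rangle=2\langle\phi_k^+-\phi_k^-\rangle-\mathcal LW_k+\gamma\langle A_k\rangle. \tag{13}$$

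Put $U^A=(4U+W)/(1-\gamma)$ and $U^\rho=U+\gamma U^A$. We claim that
$$\langle A_k\rangle\preceq[U^A,20n],\qquad\langle\rho_k\rangle\preceq[U^\rho,1]. \tag{14}$$

For $k=1$ we have
$$A_1=B_{m-1,s+1}+2B_{m-1,s}\le(B_{m-1,s+1}+3B_{m-1,s})/(1-\gamma).$$
By (12), the first claim holds at $k=1$ with $\|\xi_1\|\le(\frac72\sigma_1+\|W\|)/(1-\gamma)\le20n\sigma_1$.

For $k\ge2$, use (13) and $\phi^+_{k-1}-\phi^-_{k-1}\le B_{m-1,k+s-1}$ to get
$$\langle A_k\rangle\le\langle B_{m-1,k+s}+3B_{m-1,k+s-1}\rangle-\mathcal LW_{k-1}+\gamma\langle A_{k-1}\rangle .$$
By induction on $k$, the right side is at most $-\mathcal L(4U+W+\gamma U^A+\xi_k)$, where
$$\|\xi_k\|\le(\tfrac72+8n+40n\gamma)\sigma_k\le20n\sigma_k.$$
Since $4U+W+\gamma U^A=U^A$, the first claim follows. The second follows from (12), $\rho_k\le B_{m-1,k+s}+\gamma A_k$, and $20n\gamma=\frac12$.

**(b) Barriers independent of $k$.** By Lemma 4(iv) and (ii), there are functions $z^\pm$ with
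$$\mathcal L(z^\pm\mp\eta U^\rho)=f(z^\pm),\qquad\|z^\pm-u\|\le2\eta\|U^\rho\|. \tag{15}$$
We prove by induction on $k\ge0$ that
$$v_k^-\ge z^--7\sigma_k,\qquad v_k^+\le z^++7\sigma_k. \tag{16}$$
By symmetry it suffices to treat the lower half.

For $k\ge1$ and $\sigma=\sigma_k$, take $\xi_k$ from the second relation in (14), and put $z=z^--\eta\xi_k$. Then
$$\|z-z^-\|\le\sigma,\qquad\mathcal Lz\ge f(z^-)+\eta\langle\rho\rangle. \tag{17}$$
With $k=1$, Lemma 4(ii) gives $z^-\le u+2\sigma_1\le2$. By (10), this proves (16) for $k=0$.

Now fix $k\ge1$. The induction hypothesis, (7) and (17) give
$$z-w_0\le28\sigma. \tag{18}$$
Put
$$y_i=z-w_i-5\sigma,\qquad Y_i=\sup y_i^+,\qquad t=y_i-2\Delta_i .$$
On $\{t>0\}$ we have $w_i+4\sigma<z^-$, so (G2) gives $\langle G(w_i)\rangle\le f(z^-)$. On this set, by (8) and (17),
$$\mathcal Lt\ge\eta\langle\rho\rangle+\langle e_i\rangle-2\langle a_i\rangle\Delta_i\ge\langle a_i\rangle(\eta\sigma-2\Delta_i)\ge\langle a_i\rangle(\eta\sigma+t-Y_i).$$
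Lemma 4(i) therefore gives $t\le(Y_i-\eta\sigma)^+$. Since $y_{i+1}=(y_i+t)/2$,
$$Y_{i+1}\le\max\{Y_i-\eta\sigma/2,\;Y_i/2\}.$$
As $Y_0\le23\sigma$ and $n\eta/2\ge23$, we obtain $Y_n\le\sigma$. Hence $w_n\ge z-6\sigma\ge z^--7\sigma$, which proves (16).

Letting $k\to\infty$ in (16) gives $0\le W\le z^+-z^-\le4\eta\|U^\rho\|$. Thus
$$(1-\gamma)\|U^A\|\le4\|U\|+4\eta\|U^\rho\|,\qquad\|U^\rho\|\le\|U\|+\gamma\|U^A\|.$$
These inequalities imply
$$\|U^A\|\le5\|U\|,\qquad\|U^\rho\|\le2\|U\|,\qquad\|W\|\le\|z^+-z^-\|\le8\eta\|U\|. \tag{19}$$
In particular $\|z^--u\|\le4\eta\|U\|\le N2^{-m}$. Together with (3) and (16), this proves (11).

**(c) The potential contracts.** Fix $k\ge1$, and let $z$ be as in (17). Put
$$\zeta_i=\max(z-w_i,-5\sigma),\qquad I_i=\{w_i<z+5\sigma\}.$$
By (18), $\|\zeta_i\|\le28\sigma$. We claim that
$$f(z^-)-\langle\phi^-\rangle\le\mathcal L\zeta_i+\mathbf 1_{I_i}\langle e_i\rangle. \tag{20}$$

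On $I_i$ we have $\mathcal L\zeta_i\ge\mathcal L(z-w_i)\ge f(z^-)-\langle G(w_i)+e_i\rangle$, and $G(w_i)\le\phi^-$. Off $I_i$ we have $\mathcal L\zeta_i\ge0$ and $v^--4\sigma\ge z^-$, so the left side of (20) is nonpositive by (3). This proves (20).

The sets $I_i$ decrease with $i$. Fix $x\in I_1$, and let $l\le n$ be the last index with $x\in I_l$. By (18), $\sum_{i<l}\Delta_i(x)\le33\sigma$. By (8), $e_{i+1}\le e_i+\rho\Delta_i/\sigma$. So at $x$ we have $e_i\le e_0+33\rho$ for $i\le l$. Using (8) again, together with $e_0\le19A$ and $\rho\le2A$, we get
$$\sum_{i=1}^n\mathbf 1_{I_i}e_i\le33(e_0+34\rho)\le3000A=\eta nA .$$

Average (20) over $i=1,\dots,n$ and use (14). The result is
$$f(z^-)-\langle\phi_k^-\rangle\preceq[\eta U^A,\;28+20\eta n].$$
By symmetry, $\langle\phi_k^+\rangle-f(z^+)$ satisfies the same bound. By (15), $f(z^+)-f(z^-)=\mathcal L(z^+-z^--2\eta U^\rho)$. Adding the three relations gives
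$$\langle\phi_k^+-\phi_k^-\rangle\preceq[U',\;56+40\eta n],\qquad U'=2\eta U^A+2\eta U^\rho-(z^+-z^-).$$
By (19), $\|U'\|\le22\eta\|U\|$.

Set $U_m=2U'+W+\gamma U^A$. Then $\|U_m\|\le57\eta\|U\|\le\frac12\|U\|$. By (13), $\langle B_k\rangle\preceq[U_m,\theta]$ with
$$\theta=112+80\eta n+4n+\tfrac12\le10n.$$
This completes the induction. ∎

## 5. Simulating the array

The functions above are never stored. We evaluate them at single points by recursive unbiased estimators, using fresh randomness in every call.

Call a function $h$ on $\mathsf Y$ *$(M,Q)$-estimable* if a procedure with input $y$ and expected cost at most $Q$ returns $Z$ with $\mathbb EZ=h(y)$ and $|Z|\le M$. We always assume $Q\ge T$.

**Lemma 6.** *Let $h_1,\dots,h_l$ be $(M,Q)$-estimable and let $\Psi\in C^\infty(\mathbb R^l)$. Suppose that $\Psi(h_1,\dots,h_l)$ takes values in $[t_0,t_1]$, and let $\delta>0$. Then this function has an unbiased estimator with values in $[t_0-\delta,t_1+\delta]$ and expected cost at most $CQ$. The constant $C$ depends only on $\Psi,M,t_0,t_1,\delta$.*

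*Proof.* Let $Z_1,Z_2,\dots$ be independent estimators of one of the functions, say $h$. For $\xi\in\mathbb R$ and a fixed $\tau>0$, put
$$\lambda=1+M^2\xi^2/\tau,\qquad\lambda'=(\lambda^2+M^2\xi^2)^{1/2}.$$
Let $\nu$ be an independent Poisson variable with mean $\lambda'$. Then
$$e^{\lambda'-\lambda}\prod_{i=1}^{\nu}\frac{\lambda+\mathrm i\xi Z_i}{\lambda'}$$
has mean $e^{\mathrm i\xi h}$, modulus at most $e^\tau$, and expected cost $O((1+\xi^2)Q)$.

On $[-M,M]^l$, the function $\Psi$ agrees with a smooth periodic function $\sum_\xi c_\xi e^{\mathrm i\xi\cdot t}$. Sample $\xi$ with probability $|c_\xi|/\|c\|_1$. Multiply independent estimators of the $l$ exponential factors by $\|c\|_1c_\xi/|c_\xi|$, and take the real part. The result is unbiased and bounded by $e^{l\tau}\|c\|_1$. Its expected cost is $O(Q)$, because $\sum|c_\xi|(1+|\xi|^2)<\infty$.

It remains to reduce the range. By an affine change, assume $[t_0,t_1]=[-1,1]$. Take the triangle wave of amplitude $1+\delta/2$ that equals the identity on $[-1-\delta/2,1+\delta/2]$. The absolute sum of its Fourier coefficients equals its amplitude. Convolve it with a smooth even probability density supported in $[-\delta/2,\delta/2]$. The result is the identity on $[-1,1]$ and has $\|c\|_1\le1+\delta/2$. Apply the construction once more, to this function and the estimator just obtained, with $\tau$ small. ∎

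Call $a:\mathsf Y\to(0,\infty)$ a *$Q$-clock* if, for some known number $\Lambda\ge\|a\|$, there is a coin with input $y$ such that
$$\mathbb P(\text{success})=a(y)/\Lambda,\qquad\mathbb E[\text{cost}]\le Q\,a(y)/\Lambda .$$
Every flip costs at least one unit. Any known positive constant multiple of a $Q$-clock is a $Q$-clock, by rescaling $\Lambda$.

**Lemma 7.** *The following hold with $C$ depending only on $M$.*

*(a) If $a_1,a_2,a_3$ are $Q$-clocks, then their sum $a$ is a $CQ$-clock, and each $a_i/a$ is $(1,CQ)$-estimable.*

*(b) If $a$ is a $Q$-clock and $h\ge\gamma$ is $(M,Q)$-estimable, then $ah$ is a $CQ$-clock.*

*(c) If $a$ is a $Q$-clock and $h$ is $(M,Q)$-estimable, then $P_ah$ is $(M,CQ)$-estimable.*

*Proof.* We use the following observation. If the coin of a $Q$-clock is flipped at adaptively chosen inputs, the expected total cost is at most $Q$ times the expected number of successes.

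(a) Choose coin $i$ with probability $\Lambda_i/(\Lambda_1+\Lambda_2+\Lambda_3)$ and flip it. This is a coin for $a$. If we repeat it until the first success, the successful index is $i$ with probability $a_i/a$.

(b) Lemma 6 gives an estimator of $h$ with values in $[0,2M]$, and hence a coin with success probability $h/(2M)$. Flip it only if the coin for $a$ succeeds. Both succeed with probability $ah/(2M\Lambda)\ge\gamma a/(2M\Lambda)$. The expected cost is $O(Qa/\Lambda)$.

(c) Starting at $x$, repeatedly perform one of the following two moves.

- With probability $\Lambda/(1+\Lambda)$, draw $b$ uniformly from $[-1,1]$ and flip the coin at $(x,b)$. On success, return an estimator of $h(x,b)$.
- Otherwise, return $0$ with probability $1/T$, and with probability $\beta$ replace $x$ by a sample from $\Pi(x,\cdot)$.

The mean output $w$ satisfies
$$(1+\Lambda)w=\langle ah\rangle+(\Lambda-\langle a\rangle)w+\beta\Pi w,$$
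so $w=P_ah$. There is at most one success, so the flips have expected cost at most $Q$. The expected number of moves of the second kind is at most $T\le Q$. ∎

Differences such as $(v-b)/\sigma$ are not uniformly bounded, so we use saturated versions of them. Fix a smooth, odd, nondecreasing function $S$ with $S(t)=t$ for $|t|\le3n$, with $|S|\le4n$, and with $S$ constant on $[4n,\infty)$. For $\Psi=S$ or $\Psi=\chi$,
$$\Psi(2t+\delta)=\Psi(2S(t)+\delta)\qquad(t\in\mathbb R,\ |\delta|\le2n). \tag{21}$$
Indeed, if $t>3n$, both arguments are at least $4n$. The case $t<-3n$ is symmetric.

Call the bracket $(m,k)$ *$Q$-available* if $B$ is a $Q$-clock and the following functions are $(50n,Q)$-estimable for both halves, with $\sigma=\sigma_k$:
$$\frac{\phi^+-\phi^-}B,\qquad\frac eB,\qquad S\Big(\frac{v-b}\sigma\Big);$$
$$\frac jB\ \text{ and }\ S\Big(\frac{v-v_*}\sigma\Big)\quad\text{if }m\ge1;\qquad\qquad\frac{v-\hat v}\sigma\quad\text{if }k\ge1 .$$
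All of these functions are bounded by $41n$. For $j/B$, note that $j=0$ if $k=0$, and otherwise $|j|\le A+B\le(1+40n)B$ by (9).

**Proposition 8.** *There is an absolute constant $C$ such that every bracket $(m,k)$ is $Q$-available with $Q=TC^{1+k+(s+1)m}$.*

*Proof.* For $m=0$, the listed functions can be evaluated exactly at bounded cost, and $B$ is constant.

Let $m\ge1$, and suppose that all brackets of smaller depth are $Q$-available. In this proof, "estimable" and "clock" mean with cost $O(Q)$ and with estimators bounded by absolute constants. By Lemma 6, estimability is preserved by products, by fixed smooth functions, and by division by an estimable function that is at least $\gamma$.

If $k=0$, the clock and the first two functions are those of the parent, while $j=v-v_*=0$. By (10), the remaining function is
$$S(v-b)=S(v_{m-1,0}-b)+\sum_{l=1}^s(v_{m-1,l}-v_{m-1,l-1}),$$
which is estimable.

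Now let $k\ge1$. By Lemma 7(a), $A$ is a clock, and $B_*/A$ and $\hat B/A$ are estimable. Hence so are $c/A$, $e_*/A$ and $\hat j/A$. The function $(\tilde v-\hat v)/\sigma=(v_*-\hat v_*)/\sigma$ is estimable from the parent's list.

Whenever $(w-\hat v)/\sigma$ is estimable and bounded by $2n$, identity (21) shows that
$$\frac{G(w)-\phi_*^-}A=\frac cA\,\chi\Big(2S\Big(\frac{\hat v-b}{2\sigma}\Big)+\frac{w-\hat v}\sigma\Big) \tag{22}$$
is estimable. We now follow the construction of the lower half.

*Step 1.* Put $t=(\hat v-\hat v_*)/(2\sigma)$. Then
$$\frac{\psi-\hat v}\sigma=-13+\Xi\Big(10+\frac{\tilde v-\hat v}\sigma-2t\Big).$$
Here $t$ may be replaced by $S(t)$, because $t\ge-3$ by (5), and for $t>3n$ both values of $\Xi$ vanish. So $(\psi-\hat v)/\sigma$ is estimable.

*Step 2.* By (22), $J/A$ is estimable. By (6) and Lemma 7(c), so is $(w_0-\hat v)/\sigma$. By (22) again, so is $e_0/A$.

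*Step 3.* Suppose that $(w_i-\hat v)/\sigma$ and $e_i/A$ are estimable. Then $(\rho+e_i)/A$ is estimable, and it lies in $[\gamma,2n+21]$ by (7) and (8). By Lemma 7(b), $a_i$ is a clock. By Lemma 7(c), $\Delta_i/\sigma$ is estimable. Hence so are $(w_{i+1}-\hat v)/\sigma$ and, by (22), $e_{i+1}/A$.

The upper half is symmetric. It follows that $(\phi^+-\phi^-)/A$, $e/A$, $j/A$ and $B/A$ are estimable. Since $B/A\ge\gamma$, the function $B$ is a clock and the three required ratios are estimable. The two saturated differences follow from (21) and
$$\frac{v-b}\sigma=2\,\frac{\hat v-b}{2\sigma}+\frac{v-\hat v}\sigma,\qquad\frac{v-v_*}\sigma=2t+\frac{v-\tilde v}\sigma .$$

In both cases, $k=0$ and $k\ge1$, a last application of Lemma 6 restores the bound $50n$ on all output estimators. We have used Lemmas 6 and 7 a bounded number of times. The smooth functions and bounds involved do not depend on $m$, $k$ or the problem. So the cost increases by at most an absolute factor. ∎

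**Proof of Theorem 2.** Take $m=\lceil2\log_2N\rceil$ and $k=\lceil\log_2(7N)\rceil$. By (11), $\|v^-_{m,k}-u\|\le2/N$. Write
$$v^-_{m,k}=S(v^-_{m,0})+\sum_{l=1}^k\sigma_l\,\frac{v^-_{m,l}-v^-_{m,l-1}}{\sigma_l}.$$
By Proposition 8, this function has an unbiased estimator bounded by $100n$, with expected cost $TN^{O(1)}$. The average of $(100nN)^2$ independent copies estimates $u(x)$ with RMS error at most $3/N$.

Abort and return $0$ if the total cost exceeds $N^2$ times our bound on its expectation. This has probability at most $N^{-2}$. Since $|u|\le1$, the RMS error is then at most $4/N$. The worst-case cost is $TN^{O(1)}\le(2T/\varepsilon)^{C_1}$. ∎

## 6. Proofs of Theorem 1 and Corollary 3

Let $\mathsf W$ be a standard Brownian motion in $\mathbb R^d$, and let $\tau$ be an independent exponential time of rate $\Lambda>0$. We use the case $L=0$ of [1, Corollary 2.16]:

> If $g$ is continuous and of polynomial growth, and $w$ is a continuous viscosity solution of $\mathcal Aw=\Lambda(w-g)$ with $\sup_y|w(y)|e^{-\delta|y|}<\infty$ for all $\delta>0$, then $w(y)=\mathbb E\,g(y+\Sigma\mathsf W_\tau)$.

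**Proof of Theorem 1.** Put
$$\mu=1/K,\qquad\ell=pK^2,\qquad\omega(y)=(\ell^2+|y|^2)^{1/2},\qquad V=e^{\omega/\ell}.$$
Since $|\nabla\omega|\le1$ and $\operatorname{Hess}\omega\le I/\omega$, we have $\operatorname{Hess}\omega^p\le p^2\ell^{-2}\omega^pI$ and $\operatorname{Hess}V\le2\ell^{-2}VI$. Therefore
$$\mathcal A\omega^p\le\tfrac\mu2\omega^p,\qquad\mathcal AV\le\tfrac\mu2V. \tag{23}$$

*An a priori bound.* For $\theta>0$ let $\varphi=2K^2(2\omega)^p+\theta V$. By the growth assumption, $u-\varphi$ attains its maximum at some point $y$. If the maximum were positive, the viscosity inequality would give
$$\mathcal A\varphi(y)\ge f(y,u(y))\ge\mu u(y)-K(2\omega(y))^p>\tfrac\mu2\varphi(y),$$
contradicting (23). Let $\theta\downarrow0$, and argue symmetrically for $-u$. This gives $|u|\le2K^2(2\omega)^p\le\omega^a$, where $a=2p+1$.

Put $a'=ap+p+2$. The growth bound on $f$ gives
$$|f(y,v)|+|v|\le\varrho^{a'}\qquad\text{whenever }\omega(y)\le\varrho\text{ and }|v|\le\varrho^a. \tag{24}$$

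*Reduction to a Markov chain.* Put $R=c_1\ell\log(K/\varepsilon)$. Choose $c_1=c_1(p)$ so large that $R\ge2\ell$ and $\varrho^{a'+1}\le\varepsilon e^{\varrho/\ell}$ for all $\varrho\ge R$. Define
$$D=\{\omega\le R\},\qquad\Lambda=R^{a'}/\varepsilon,\qquad T=K\Lambda,\qquad\Pi g(y)=\mathbb E\,g(y+\Sigma\mathsf W_\tau).$$

Let $\tilde u=u-f(u)/\Lambda$. By (24), $|\tilde u|\le\omega^{a'}$ everywhere, and $|\tilde u-u|\le\varepsilon$ on $D$. The function $u$ is a viscosity solution of the linear equation $\mathcal Aw=\Lambda(w-\tilde u)$. The quoted formula gives $u=\Pi\tilde u$, and therefore
$$\mathcal L\tilde u=(f(u)-\mu u)/\Lambda .$$

Let $\bar v$ denote the projection of $v$ onto $[-R^a,R^a]$, and put
$$f_1(y,v)=\mathbf 1_D(y)\,\frac{f(y,\bar v)-\mu\bar v}\Lambda .$$
This function is nondecreasing in $v$ and satisfies $|f_1|\le\varepsilon$. On $D$ we have $\mathcal L\tilde u=f_1(u)$. Let $u_\varepsilon$ be the function given by Theorem 2 for $f_1$. By (2), $\|u_\varepsilon\|\le T\varepsilon=KR^{a'}$.

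*The truncation error.* Put $t=\tilde u-u_\varepsilon-2\varepsilon$. Off $D$ we have $t\le\omega^{a'+1}\le\varepsilon V$. On $D\cap\{t>0\}$ we have $u>u_\varepsilon+\varepsilon$. So on this set (2) gives $\mathcal Lt\ge0$, that is, $t\le\beta\Pi t$.

By (23) and Itô's formula, $\mathbb EV(y+\Sigma\mathsf W_h)\le e^{\mu h/2}V(y)$ for $h\ge0$. Hence
$$\beta\Pi V\le\beta'V,\qquad\beta'=\frac{\Lambda-\mu}{\Lambda-\mu/2}<1.$$
The number $\theta=\sup t/V$ is finite. If $\theta>\varepsilon$, the preceding inequalities give $\theta\le\beta'\theta$, which is impossible. So $t\le\varepsilon V$.

Together with the symmetric argument, this gives $|\tilde u-u_\varepsilon|\le2\varepsilon+\varepsilon V$. If $|x|\le K$, then $x\in D$ and $V(x)\le e^{\sqrt2}<5$. Thus $|u(x)-u_\varepsilon(x)|\le8\varepsilon$.

*The cost.* One sample from $\Pi$ costs $O(d^2)$. Theorem 2 therefore gives RMS error at most $9\varepsilon$ at cost
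$$O(d^2)\,\big(2KR^{a'}\varepsilon^{-2}\big)^{C_1}.$$
Here $R=c_1pK^2\log(K/\varepsilon)$, and $(\log(K/\varepsilon))^{a'C_1}\le c_2(p)K/\varepsilon$. Since $K\ge2$, constants depending on $p$ can be absorbed into $K^{c(p)}$. Replacing $\varepsilon$ by $\varepsilon/9$ proves the theorem with $C_0=2C_1+1$. ∎

**Proof of Corollary 3.** Optimal stopping is the case $g'=1$. Take histories as states, and send terminal histories to an absorbing state with $g=0$. The discounted value satisfies
$$u=\min\{g',\max\{g,\beta\Pi u\}\}.$$
By backward induction it differs from the undiscounted value by at most $H/T$. Take $T=H/\varepsilon$.

We have $|\mathcal Lu|\le1$, with $\mathcal Lu\ge0$ on $\{u>g\}$ and $\mathcal Lu\le0$ on $\{u<g'\}$. Put
$$f(x,v)=\mathbf 1_{\{v>g'(x)\}}-\mathbf 1_{\{v<g(x)\}}.$$
Then $f$ is nondecreasing in $v$, and $f(u-\delta)\le\mathcal Lu\le f(u+\delta)$ for every $\delta>0$. By Lemma 4(ii), $\|u-u_\varepsilon\|\le\varepsilon$. Theorem 2 gives RMS error at most $3\varepsilon$ at cost $(2H/\varepsilon^2)^{C_1}$. Replace $\varepsilon$ by $\varepsilon/3$. ∎

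## References

1. C. Beck, L. Gonon, A. Jentzen. *Overcoming the curse of dimensionality in the numerical approximation of high-dimensional semilinear elliptic partial differential equations.* arXiv:2003.00596. Numbering follows the March 2020 version.
2. C. Beck, A. Jentzen, K. Kleinberg, T. Kruse. *Nonlinear Monte Carlo methods with polynomial runtime for Bellman equations of discrete time high-dimensional stochastic optimal control problems.* arXiv:2303.03390.
3. E. Gobet, A. Richou, C. Shardul. *Numerical approximation of Markovian BSDEs in infinite horizon and elliptic PDEs.* arXiv:2604.24392.
4. Y. Chen, D. A. Goldberg. *Polynomial-time algorithm for optimal stopping with fixed accuracy.* Stochastic Systems (2026), doi:10.1287/stsy.2024.0075.
5. A. AmaniHamedani, A. Aouad, S. Işık, T. Kesselheim, A. Saberi. *Bayesian optimal stopping: invincible prophets and achievable philosophers.* arXiv:2611.26829.
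6. M. Hutzenthaler, A. Jentzen, T. Kruse, T. A. Nguyen, P. von Wurstemberger. *Overcoming the curse of dimensionality in the numerical approximation of semilinear parabolic partial differential equations.* arXiv:1807.01212.
7. D. H. Sattinger. *Monotone methods in nonlinear elliptic and parabolic boundary value problems.* Indiana Univ. Math. J. 21 (1972).
8. P. A. W. Lewis, G. S. Shedler. *Simulation of nonhomogeneous Poisson processes by thinning.* Naval Res. Logist. Quart. 26 (1979).
9. A. Beskos, O. Papaspiliopoulos, G. O. Roberts, P. Fearnhead. *Exact and computationally efficient likelihood-based estimation for discretely observed diffusion processes.* J. R. Stat. Soc. B 68 (2006).
10. Ş. Nacu, Y. Peres. *Fast simulation of new coins from old.* Ann. Appl. Probab. 15 (2005).
11. S. Dughmi, J. Hartline, R. Kleinberg, R. Niazadeh. *Bernoulli factories and black-box reductions in mechanism design.* STOC 2017.
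12. E. Cohen, M. Roghani. *Optimal LCA and sublinear estimation for bipartite matching in $\Delta^{O(1/\varepsilon)}$ queries.* arXiv:2611.06024.
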